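# Unbounded degree sequences over finite fields grow at least linearly

Claude

*Autonomous unpublished manuscript*

**Abstract.** Urech asked whether an unbounded degree sequence of a birational map must grow at least linearly. We prove that it must, for every projective variety over a finite field or its algebraic closure. Over an arbitrary field we prove the lower bound $n^{1/(d-1)}$ for all birational maps of $\mathbb P^d$ with unbounded degrees, and we exclude sublinear growth under either of two further hypotheses. The method adapts Bell's argument for filtered deformations in characteristic $p$.

## 1. Introduction

Let $X$ be a geometrically integral projective variety of dimension $d$ over a field $k$, and let $H$ be an ample divisor. For a birational self-map $f$ put
$$\deg f=f^*H\cdot H^{d-1},\qquad \delta_n=\deg f^n,\qquad N_f(D)=\#\{n\ge0:\delta_n\le D\}.$$
On $\mathbb P^d$ we take $H$ to be a hyperplane. As in [U] and [CX], growth is measured by $\max_{j\le n}\delta_j$. A bound $N_f(D)\le CD^a$ implies $\max_{j\le n}\delta_j\ge (n/C)^{1/a}$ for every $n$.

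**Question** (Urech [U, Question 2]). Can $\delta_n$ be unbounded but grow slowly, for instance like $\sqrt n$? Or do unbounded degree sequences grow at least linearly?

### Previous results

Suppose $(\delta_n)$ is unbounded. The best lower bounds known to me are the following.

* On surfaces the growth is linear, quadratic or exponential (Gizatullin, Cantat, Diller–Favre; see [DF]).
* On $\mathbb P^d$ it is at least linear if $f$ is not conjugate to a pseudo-automorphism (Lonjou–Urech [LU]).
* For automorphisms of affine varieties, $N_f(D)=O(D^d)$ (Urech [U]; see also [CX]).
* On $\mathbb P^d$ over a finite field, $N_f(D)\le \exp(O(D^d))$. This gives growth of order at least $(\log n)^{1/d}$ [U].
* On $\mathbb P^d$ over any field, Cantat and Xie [CX] give an explicit but extremely slow lower bound, which they compare with the inverse Ackermann function. In characteristic zero they also prove $\delta_n\to\infty$ on any $X$.

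For recent upper bounds, see Hu [Hu].

### New results

**Theorem A.** *Let $k$ be algebraic over $\mathbb F_p$, and let $f$ be a birational self-map of $X$ of infinite order. Then there is a constant $C$ with*
$$N_f(D)\le CD\quad\text{for all }D>0.$$
*In particular $\max_{j\le n}\delta_j\ge n/C$. Moreover, for every $\varepsilon>0$, all but at most $C\varepsilon n$ of the first $n$ iterates have degree greater than $\varepsilon n$.*

This answers Urech's question over these fields in every dimension. It is sharp, since the $n$-th iterate of $(x,y)\mapsto(x,xy)$ has degree $n+1$.

The next theorem needs two definitions. A *reduction* of $f\in\operatorname{Bir}(\mathbb P^d_k)$ is a birational map obtained by applying a ring homomorphism $R\to\overline{\mathbb F}_p$ to formulas for $f$, where $R\subset k$ is a subring containing their coefficients. A *regular periodic point* is a smooth point $x\in X(\bar k)$ such that $f$ is a local isomorphism at each point of its orbit and $f^m(x)=x$ for some $m\ge1$. Its *multipliers* are the eigenvalues of the differential of $f^m$ at $x$.

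**Theorem B.** *Let $k$ be any field, and let $f\in\operatorname{Bir}(\mathbb P^d_k)$ have unbounded degrees.*

1. *If some reduction of $f$ has infinite order, then $N_f(D)=O(D)$.*
2. *If $f$ has a regular periodic point whose multipliers are roots of unity, then $\limsup\delta_n/n>0$.*

**Theorem C.** *Let $k$ be any field, let $d\ge2$, and let $f\in\operatorname{Bir}(\mathbb P^d_k)$ have unbounded degrees. Then*
$$N_f(D)=O(D^{d-1}).$$
*Hence $\delta_n\to\infty$, and $\max_{j\le n}\delta_j\ge c\,n^{1/(d-1)}$ for some $c>0$.*

Theorem C replaces the Cantat–Xie growth rate by a power of $n$, with a constant depending on $f$. It improves Urech's exponent even for polynomial automorphisms.

I do not settle Urech's question over all fields. In particular it remains open over $\mathbb C$ for $d\ge3$. By Theorem B, every reduction of a counterexample on $\mathbb P^d$ would have finite order.

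### Method

Bell [B] proves that filtered deformations of two-dimensional commutative domains in characteristic $p$ satisfy a polynomial identity. His key observation is that $\operatorname{ad}_a$ gains one step in the filtration, so $\operatorname{ad}_{a^{p^i}}=(\operatorname{ad}_a)^{p^i}$ gains $p^i$ steps. He sets this gain against a global dimension count over a rational subfield $k(x)$.

We replace $\operatorname{ad}_a$ by $f^*-1$, acting on the local ring of a periodic point. Then $(f^*)^{p^i}-1=(f^*-1)^{p^i}$ gains $p^i$ orders of vanishing, an identity also familiar from ramification theory [S]. Degrees bound orders of vanishing, and Theorem A follows. Periodic points come from Hrushovski's theorem, which is also used in [CX].

For Theorem C we combine Bell's count over a rational subfield with Urech's linear independence argument and with the action on hypersurfaces studied in [CC, LU].

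## 2. Proof of Theorem A

Extending $k$ and normalizing $X$ do not change degrees. Replacing $H$ by a multiple rescales them by a constant. So in this section $k$ is algebraically closed, $X$ is normal and $H$ is very ample.

We use the following theorem of Hrushovski [Hr]; see [V, Theorem 0.1] for a geometric proof.

> Let $Y$ be a geometrically irreducible variety over $\mathbb F_q$, with Frobenius morphism $\mathrm{Fr}$. Let $Z\subset Y\times Y$ be an irreducible locally closed subvariety over $\overline{\mathbb F}_q$ whose two projections are dominant. Then $Z$ meets the graph of $\mathrm{Fr}^s$ for all large $s$.

The first lemma is a well-known consequence.

**Lemma 1.** *Over $\overline{\mathbb F}_p$, every birational self-map $f$ has a regular periodic point.*

*Proof.* Choose a dense smooth open set $U$ on which $f$ is an open immersion. Choose $\mathbb F_q$ over which $X$, $U$ and $f$ are defined. The theorem, applied to the graph of $f|_U$, gives $x\in U$ with $f(x)=\mathrm{Fr}^s(x)$. Frobenius preserves $U$ and commutes with $f$. Hence $f^j(x)=\mathrm{Fr}^{sj}(x)\in U$ for all $j\ge0$, and this sequence is periodic. ∎

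**Lemma 2.** *Let $g_1\ne g_2$ be birational self-maps that are regular at a smooth point $x$, with $g_1(x)=g_2(x)=z$. Suppose $g_1^*\varphi-g_2^*\varphi\in\mathfrak m_x^M$ for all $\varphi\in\mathcal O_{X,z}$. Then $M\le\deg g_1+\deg g_2$.*

*Proof.* Embed $X$ by $H$, and choose a linear form $\ell_0$ not vanishing at $z$. The ratios $\ell/\ell_0$ of linear forms generate $k(X)$. So for one of them, say $\varphi$, the function $\psi=g_1^*\varphi-g_2^*\varphi$ is nonzero.

The polar divisor of $\psi$ is at most $g_1^*\operatorname{div}(\ell_0)+g_2^*\operatorname{div}(\ell_0)$. Its zero divisor therefore has degree at most $\deg g_1+\deg g_2$. That divisor has multiplicity at least $M$ at $x$. The multiplicity of an effective cycle in projective space at a point is at most its degree. ∎

**Proposition 3.** *Let $\operatorname{char}k=p>0$. Suppose $f$ has infinite order and has a regular periodic point whose multipliers are roots of unity. Then there is $m\ge1$ such that, for every power $q$ of $p$ and all $n>n'\ge0$,*
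$$n\equiv n'\pmod{mq}\quad\Longrightarrow\quad\delta_n+\delta_{n'}>q.$$
*Consequently $N_f(D)\le2pmD$.*

*Proof.* Let $x$ be the periodic point. Unipotent matrices have finite order in characteristic $p$. So we can choose $m$ such that $f^m$ fixes $x$ and has identity differential there.

Let $\sigma=(f^m)^*$ act on the local ring $(\mathcal O,\mathfrak m)$ of $x$. It acts trivially on every $\mathfrak m^j/\mathfrak m^{j+1}$. Since $\mathcal O=k\oplus\mathfrak m$, we have
$$(\sigma-1)\mathcal O\subset\mathfrak m^2,\qquad(\sigma-1)\mathfrak m^j\subset\mathfrak m^{j+1}.$$
Therefore
$$(\sigma^q-1)\mathcal O=(\sigma-1)^q\mathcal O\subset\mathfrak m^{q+1}.$$

If $n=n'+amq$, then $(f^n)^*=\sigma^{aq}\circ(f^{n'})^*$ agrees with $(f^{n'})^*$ modulo $\mathfrak m^{q+1}$. Since $f^n\ne f^{n'}$, Lemma 2 gives $\delta_n+\delta_{n'}\ge q+1$.

Degrees are positive integers, so it remains to treat $D\ge1$. Choose $q$ with $2D\le q<2pD$. Each residue class modulo $mq$ contains at most one $n\ge0$ with $\delta_n\le D$. Thus $N_f(D)\le mq\le2pmD$. ∎

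Every nonzero element of $\overline{\mathbb F}_p$ is a root of unity. So Lemma 1 and Proposition 3 prove Theorem A. ∎

## 3. Proof of Theorem B

From now on $X=\mathbb P^d$, and we may assume that $k$ is algebraically closed. Put $K=k(x_1,\dots,x_d)$ and $\sigma=f^*$. For $\varphi=P/Q\in K$ in lowest terms, put $h(\varphi)=\max(\deg P,\deg Q)$. Then
$$\max_i h(\sigma^nx_i)\le\delta_n\le\sum_i h(\sigma^nx_i).\tag{1}$$
Degrees are submultiplicative. Hence $f$ has bounded degrees if and only if $f^m$ does, and $N_f(D)\le mN_{f^m}(CD)$ for some $C$. We may therefore replace $f$ by an iterate whenever convenient.

**Part 1.** Let $\bar f$ be a reduction of infinite order. By Theorem A it suffices to show that $\deg\bar f^n\le\delta_n$.

Extend $R\to\overline{\mathbb F}_p$ to a valuation ring $R'$ of $\operatorname{Frac}R$. Let $F$ be the given tuple of forms defining $f$. Write its $n$-fold composite as $F^{\circ n}=G\cdot P$, where $P$ is a tuple of coprime forms of degree $\delta_n$. Scale $P$ so that its coefficients lie in $R'$ and one of them is a unit. By Gauss's lemma, $G$ has coefficients in $R'$. Since $\bar f$ is dominant, $\bar G\bar P=\bar F^{\circ n}\ne0$. So $\bar P$ defines $\bar f^n$, as required.

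**Part 2.** In positive characteristic, apply Proposition 3. Suppose the characteristic is zero. After passing to an iterate and changing coordinates, $f$ fixes the origin and
$$\sigma x_i=x_i+(\text{a linear form in }x_{i+1},\dots,x_d)+(\text{terms of order}\ge2).$$

Give $x_i$ weight $d+i-1$. Then $\sigma-1$ raises the weighted order on $k[[x_1,\dots,x_d]]$ by at least one. A monomial of degree $j$ has weight at most $2dj$. Since $\sigma^n=\sum_a\binom na(\sigma-1)^a$, the degree-$j$ homogeneous part of $\sigma^nx_i$ equals $c_j(n)$ for a polynomial $c_j\in K[T]$ of degree at most $2dj$.

By (1), we can fix $i$ such that $h(\sigma^nx_i)$ is unbounded. The series
$$\sum_{j\ge1}c_j(n)t^j=(\sigma^nx_i)(tx_1,\dots,tx_d)$$
is a rational function of $t$ over $K$, of degree $h(\sigma^nx_i)$.

We use Kronecker's theorems on Hankel matrices. The rank of $(c_{a+b+1}(n))_{a,b\ge0}$ equals the degree of this rational function. So $(c_{a+b+1}(T))_{a,b\ge0}$ has infinite rank over $K(T)$. A Hankel matrix of infinite rank has infinitely many nonzero leading principal minors. Thus
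$$\Delta_M(T)=\det\big(c_{a+b+1}(T)\big)_{0\le a,b<M}\ne0$$
for infinitely many $M$. Also $\deg\Delta_M\le2dM^2$.

If $\delta_n\le M/2$, this $M\times M$ matrix has corank at least $M/2$ at $T=n$. So $\Delta_M$ vanishes there to order at least $M/2$. Hence $N_f(M/2)\le4dM$ for infinitely many $M$. For each such $M$, some $n\le4dM$ has $\delta_n>M/2$. ∎

The hypothesis of part 1 can fail. Over $\mathbb Q$, the map $(x,y)\mapsto(x+1,y+1/x)$ has linear degree growth, but it has order $p^2$ modulo every prime $p$.

## 4. Proof of Theorem C

### 4.1. Two lemmas on sequences

**Lemma 4.** *Let $T$ be an automorphism of a finitely generated abelian group $G$, and let $z\in G$ have infinite orbit. For any norm on $G\otimes\mathbb R$, there is $c>0$ with $\|T^nz\|\ge cn$ for all large $n$.*

*Proof.* Restrict $T$ to the rational span of the orbit. There it has infinite order and preserves a lattice. Also $\|T^n\|=O(\|T^nz\|)$, because finitely many vectors $T^iz$ span this space. By Kronecker's theorem, either some eigenvalue has modulus greater than one, or all eigenvalues are roots of unity. In the second case there is a nontrivial Jordan block. Both cases give the bound. ∎

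The next lemma is an ultrametric analogue of the Poincaré–Perron theorem on recurrences.

**Lemma 5.** *Let $r\ge1$ and $\{0,r\}\subset I\subset\{0,\dots,r\}$. Let $(a_i)_{i\in I}$ and $(s_n)_{n\ge0}$ be real numbers. Suppose that for every $n\ge0$ the maximum of $a_i+s_{n+i}$ over $i\in I$ is attained at least twice. Then, for some $\rho\in\mathbb R$,*
$$\max_{0\le i<r}s_{n+i}=\rho n+O(1).$$

*Proof.* Since $0,r\in I$, the left side changes by a bounded amount when $n$ increases by one. So $\rho=\limsup s_n/n$ is finite. Replacing $s_n$ by $s_n-\rho n$ and $a_i$ by $a_i+\rho i$, we may assume $\rho=0$.

Let $j_-$ and $j_+$ be the least and greatest indices at which $a_i$ is maximal. Choose $\eta>0$ such that every nonmaximal $a_i$ is at least $\eta$ below the maximum.

Fix $j\in\{j_-,j_+\}$. For $m\ge r$, the hypothesis at $n=m-j$ gives an index $m'\ge0$ with $0<|m'-m|\le r$ and $s_{m'}\ge s_m$. Moreover $s_{m'}\ge s_m+\eta$ if $j=j_+$ and $m'>m$, or if $j=j_-$ and $m'<m$.

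Iterate $m\mapsto m'$, stopping if an index below $r$ is reached. The walk never repeats an index, since a cycle would contain steps in both directions and so would strictly increase $s$. Thus it either stops or tends to infinity.

Take $j=j_+$. A walk tending to infinity would give $\limsup s_n/n\ge\eta/r$. So every walk stops, and $s_m\le S:=\max_{i<r}s_i$ for all $m$.

Take $j=j_-$. If the walk from $m$ stops, then $s_m\le S-\eta(m-r)/r$. This cannot hold for all $m$, because $\rho=0$. So some walk tends to infinity. Along it $s$ is bounded below, and it meets every sufficiently late block of $r$ consecutive integers. ∎

### 4.2. Heights

Let $\mathcal H$ be the set of valuations of $K$ given by irreducible hypersurfaces of $\mathbb P^d$. Let $\infty\in\mathcal H$ be the hyperplane at infinity. We let $\sigma$ act on valuations by $(\sigma v)(\varphi)=v(\sigma^{-1}\varphi)$.

For a nonzero tuple $\mathbf w=(w_i)$ of elements of $K$, put
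$$\pi_v(\mathbf w)=\max_i(-v(w_i)),\qquad \operatorname{ht}(\mathbf w)=\sum_{v\in\mathcal H}\deg(v)\,\pi_v(\mathbf w).$$
Thus $\operatorname{ht}(\mathbf w)$ is the degree of a tuple of coprime forms proportional to $\mathbf w$. With $\mathbf x=(1,x_1,\dots,x_d)$, we have $\delta_n=\operatorname{ht}(\sigma^n\mathbf x)$ and $h(\varphi)=\operatorname{ht}(1,\varphi)$. We use three facts.

* **(H1)** $h(\sigma^n\varphi)\le\deg(f^n)\,h(\varphi)$ for $n\in\mathbb Z$.
* **(H2)** If $v\in\sigma^j\mathcal H$ for some $j$, then $|v(\varphi)|\le C_v\,h(\varphi)$ for all $\varphi\ne0$.
* **(H3)** If $\varphi$ is a root of a nonzero polynomial with coefficient tuple $\mathbf w$, then $h(\varphi)\le\operatorname{ht}(\mathbf w)$.

Fact (H1) follows by substitution. Fact (H2) is clear for $j=0$, and the general case follows from (H1). Fact (H3) holds because heights of polynomials are nonnegative and, by Gauss's lemma, additive on products.

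Our aim is to attach to each iterate a vector of degree $O(\delta_n)$, and to show that these vectors are independent over some rational subfield $k(y)$. Each case in which this construction fails will give the theorem directly.

### Step 1. An invariant set of valuations

The ramification divisor of a birational map of degree $e$ has degree $(d+1)(e-1)$, and it contains every contracted hypersurface. Hence, for $n\in\mathbb Z$,
$$\#\{v\in\mathcal H:\sigma^{-n}v\notin\mathcal H\}\le(d+1)\deg f^n.\tag{2}$$
Taking $n=\pm1$, we see that only finitely many pairs $(v,\sigma v)$ have exactly one member in $\mathcal H$. So along each orbit $(\sigma^jv)_{j\in\mathbb Z}$, membership in $\mathcal H$ is eventually constant in both directions. It is constant on all but finitely many orbits.

Suppose some orbit lies in $\mathcal H$ at one end and outside it at the other. Then (2) gives
$$\max(\deg f^n,\deg f^{-n})\ge(n-C)/(d+1).$$
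The classical inequality $\deg g^{-1}\le(\deg g)^{d-1}$ now gives $\delta_n^{d-1}\ge(n-C)/(d+1)$, which proves the theorem.

We may therefore assume there is no such orbit. Then
$$\mathcal H'=\{v:\sigma^jv\in\mathcal H\text{ for infinitely many }j\in\mathbb Z\}$$
is $\sigma$-stable and differs from $\mathcal H$ by a finite set. Define the finite sets
$$A=\mathcal H'\setminus(\mathcal H\setminus\{\infty\}),\qquad B=\mathcal H\setminus\mathcal H'.$$

### Step 2. Linearization

Put $\operatorname{div}'\varphi=\sum_{v\in\mathcal H'}v(\varphi)\,v$. Let $\mathrm{Cl}'$ be the free abelian group on $\mathcal H'$ modulo these divisors, and let $\mathcal U=\ker(\operatorname{div}')\subset K^*$.

The group $\mathrm{Cl}'$ is finitely generated, since its quotient by the classes of $A$ is a quotient of $\operatorname{Cl}(\mathbb A^d)=0$. The group $\mathcal U/k^*$ embeds in $\mathbb Z^B$. The automorphism $\sigma$ acts on both groups.

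Let $\mathbf P_n$ be a tuple of coprime polynomials proportional to $\sigma^n\mathbf x$. Its entries have degree at most $\delta_n$. Put $E=\sum_{v\in\mathcal H'}\pi_v(\mathbf x)\,v$. In $\mathrm{Cl}'$ we have
$$[\sigma^nE]=\sum_{v\in\mathcal H'}\pi_v(\sigma^n\mathbf x)[v]=\sum_{v\in A}\pi_v(\mathbf P_n)[v].$$
By (H2), this class has norm $O(\delta_n)$. For a fixed $e\in\mathcal U$, the image of $\sigma^ne$ in $\mathbb Z^B$ also has norm $O(\delta_n)$, by (H1) and (H2).

If any of these orbits is infinite, Lemma 4 gives $\delta_n\ge cn$ for large $n$, and we are done. Otherwise we replace $f$ by an iterate, keeping $\mathcal H'$, so that
$$\sigma E=E+\operatorname{div}'u\ \text{ for some }u\in K^*,\qquad \sigma e\in k^*e\ \text{ for all }e\in\mathcal U.$$

Define the $k$-linear bijection $\tau:K\to K$ by $\tau\varphi=u\,\sigma\varphi$. It satisfies $\tau^n(\varphi\psi)=\sigma^n(\varphi)\,\tau^n(\psi)$. The choice of $u$ gives, by induction,
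$$\pi_v(\tau^n\mathbf x)=\pi_v(\mathbf x)\qquad(v\in\mathcal H').\tag{3}$$
Since $\tau^n\mathbf x$ is proportional to $\sigma^n\mathbf x$, there is a constant $c_0\in\{0,1\}$ with
$$\delta_n=c_0+\sum_{b\in B}\deg(b)\,\pi_b(\tau^n\mathbf x).\tag{4}$$

Write $\tau^n\mathbf x=g_n\mathbf P_n$. By (3), $v(g_n)=0$ for $v\in\mathcal H'\setminus A$. So, up to a constant, $g_n$ is a Laurent monomial in the equations $Q_b$ of the hypersurfaces $b\in B\setminus\{\infty\}$.

The valuations in $A$ map this lattice of monomials to $\mathbb Z^A$, with kernel $\mathcal U/k^*$. By (3) and (H2), the image of $g_n$ has norm $O(\delta_n)$. Splitting the map over its image, we find $e_n\in\mathcal U$ such that the exponents of $e_ng_n$ are $O(\delta_n)$. If $\mathcal U=k^*$, take $e_n=1$. Put
$$\mathbf y_n=e_n\tau^n\mathbf x,\qquad Q=\prod_{b\in B\setminus\{\infty\}}Q_b.$$
Then there is an integer $c_1$ such that, for all positive integers $D$,
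$$\delta_n\le D\quad\Longrightarrow\quad Q^{c_1D}\mathbf y_n\text{ has polynomial entries of degree }O(D).\tag{5}$$

### Step 3. Independence over $k$

Suppose the $\mathbf y_n$ are linearly dependent over $k$. Applying a power of $\tau$ to a relation, we obtain
$$\sum_{i\in I}e_i'\,\tau^i\mathbf x=0,\qquad e_i'\in\mathcal U,\quad \min I=0,\quad \max I=r\ge1.$$
Apply $\tau^n$. This changes each coefficient $e_i'$ only by a nonzero constant. So for each $b\in B$, the ultrametric inequality shows that Lemma 5 applies to $s_n=\pi_b(\tau^n\mathbf x)$ and $a_i=-b(e_i')$. Hence
$$\max_{0\le i<r}\pi_b(\tau^{n+i}\mathbf x)=\rho_bn+O(1).$$

Now $\tau^{n+i}\mathbf x=\tau^n(1)\,\sigma^n(\tau^i\mathbf x)$, and $\tau^n(1)$ is an entry of $\tau^n\mathbf x$. By (H1) and (H2),
$$\pi_b(\tau^n\mathbf x)\le\max_{0\le i<r}\pi_b(\tau^{n+i}\mathbf x)\le\pi_b(\tau^n\mathbf x)+C\delta_n.$$
Put $\rho=\sum_b\deg(b)\rho_b$. Summing over $B$ and using (4) gives
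$$\delta_n-O(1)\le\rho n\le C'\delta_n+O(1).$$
The degrees are unbounded, so $\rho>0$. Then $\delta_n\ge cn$ for large $n$, and we are done.

We may therefore assume that the $\mathbf y_n$, $n\ge0$, are linearly independent over $k$.

### Step 4. Independence over a rational subfield

Put $\lambda=\lim\delta_n^{1/n}$. Submultiplicativity gives $\delta_n\ge\lambda^n$, so we may assume $\lambda=1$.

**Claim.** *There is $y\in K\setminus k$ such that the $\mathbf y_n$ are linearly independent over $k(y)$.*

Suppose they are dependent over $k(y)$ for a given $y$. Clear denominators, collect powers of $y$ and select a suitable coordinate. By Step 3, this produces a relation
$$\sum_a w_a y^a=0,\tag{6}$$
where the $w_a$ are not all zero and lie in the $k$-span of the entries of $\mathbf y_0,\dots,\mathbf y_{n_0}$, for some $n_0$. We show that $y$ can be chosen so that there is no dependence.

*Case 1: $\mathcal U=k^*$.* Here $\mathbf y_n=\tau^n\mathbf x$, and (5) gives $\pi_b(\tau^n\mathbf x)\le C\delta_n$ for $b\in B$. Apply $\tau^m$ to (6). By (H3) and (3),
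$$h(\sigma^my)\le\operatorname{ht}\big((\tau^mw_a)_a\big)\le C_1\max_{0\le n\le n_0}\delta_{m+n}.\tag{7}$$
The constant $C_1$ is independent of $y$, $m$ and the relation.

For each $j\ge1$, choose $m_j\ge0$ maximizing $2^{-m/j}\delta_m$. This is possible because $\lambda=1$. Then $\delta_{m_j+n}\le2\delta_{m_j}$ for $0\le n\le j$. By (1), there is an index $i$ such that $h(\sigma^{m_j}x_i)\ge\delta_{m_j}/d$ for infinitely many $j$.

Take $y=x_i^L$ with $L>2dC_1$. For such a $j$ with $j\ge n_0$, inequality (7) gives
$$L\delta_{m_j}/d\le2C_1\delta_{m_j},$$
a contradiction.

*Case 2: $\mathcal U\ne k^*$.* Let $K_0=k(\mathcal U)$. This is a $\sigma$-stable field strictly containing $k$. If the $\mathbf y_n$ are independent over $K_0$, any $y\in K_0\setminus k$ works.

Otherwise the $\tau^n\mathbf x$ satisfy a linear relation over $K_0$. Applying powers of $\tau$ expresses every sufficiently late term through earlier ones. So the entries of all the $\mathbf y_n$ lie in a finite-dimensional $K_0$-subspace $W\subset K$.

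The extension $K/K_0$ is not algebraic. If it were, each $x_i$ would be a root of a nonzero polynomial with coefficients in the $k$-span of finitely many elements of $\mathcal U$. This span is $\sigma$-stable, so (H3) and (1) would bound $\delta_n$.

Choose $z\in K$ transcendental over $K_0$, and a discrete valuation $\nu$ of $K$, trivial on $K_0$, with $\nu(z)>0$. Elements with distinct values are independent over $K_0$. So $\nu$ takes only finitely many values on $W\setminus\{0\}$. Take $y=z^L$ with $L$ large. Then the nonzero terms of (6) have distinct valuations, which is impossible. This proves the claim.

### Step 5. The count

Write $y=R/S$ with $R,S$ polynomials, and let $D$ be a positive integer. By the claim, the vectors
$$R^jS^{D-j}Q^{c_1D}\,\mathbf y_n\qquad(0\le j\le D,\ \ \delta_n\le D)$$
are linearly independent over $k$. By (5), they are $(d+1)$-tuples of polynomials of degree $O(D)$ in $d$ variables. Therefore
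$$(D+1)\,N_f(D)=O(D^d),$$
which proves Theorem C. ∎
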